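\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathbf g}
\newcommand{\scri}{\mathscr I}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dep}{dep}

\begin{document}

\title[Stationary spacetimes from scattering at null infinity]{Global Recovery of a Stationary Spacetime from Its Scattering Operator at Null Infinity}
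\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scattering operator of the linear wave equation, from past to future null infinity, determines a smooth stationary asymptotically flat spacetime outside its ergoregion, up to the natural coordinate and conformal gauge.
The mass is arbitrary, the metric is not prescribed on any open set, and black holes are allowed.
No further symmetry, analyticity, nontrapping condition, or field equation is assumed.
When the mass is positive, the waves with time delay less than \(T\) determine the region of optical depth less than \(T/2\), for every real \(T\).
For stars and static black holes without potential, the conclusion is an isometry.
We also show that the conformal gauge is unavoidable and that the depth \(T/2\) is sharp for static spacetimes.
\end{abstract}

\maketitle

\section{Introduction and main result}

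We study the recovery of a stationary gravitational field from waves that are sent in from infinity and observed at infinity.
Let \(\Sigma\) be a connected three-dimensional manifold and let \(X=\R_t\times\Sigma\).
Let \(\g\) be a smooth Lorentzian metric and \(V\) a smooth real function on \(X\), both independent of \(t\), and suppose that the level sets of \(t\) are spacelike Cauchy hypersurfaces.
Suppose that a closed subset of \(\Sigma\), called the end, is identified by a chart with \(\{x\in\R^3:|x|\geq R_0\}\).
Write \(x=r\omega\), and let \(\cO^{-k}\) consist of the products of \(r^{-k}\) with functions of \((1/r,\omega)\) that are smooth up to \(1/r=0\).
For tensors this notation refers to Cartesian components.
We call \((X,\g,V)\) \emph{admissible with mass} \(m\in\R\) if, for large \(r\),
\begin{equation}\label{eq:class}
\g=-\Bigl(1-\frac{2m}r\Bigr)\dd t^2+\Bigl(1-\frac{2m}r\Bigr)^{-1}\dd r^2+r^2\dd\omega^2+\cO^{-2},
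\qquad V\in\cO^{-3}.
\end{equation}
These are the standard asymptotics of an isolated stationary system, as in \cite{Hi}.
They include the Kerr and Kerr--Newman exteriors.
The complement of the end need not be compact.

Put \(r_*=r+2m\log(r-2m)\), \(u=t-r_*\), and \(v=t+r_*\).
Past null infinity \(\scri^-\) has coordinates \((v,\omega)\), and future null infinity \(\scri^+\) has coordinates \((u,\omega)\).
For \(F\in C_c^\infty(\scri^-)\), let \(\phi^F\) be the causal solution of
\begin{equation}\label{eq:forward}
P\phi:=(\Box_\g+V)\phi=0\quad\text{in }X,
\qquad r\phi|_{\scri^-}=F.
\end{equation}
The scattering operator assigns to \(F\) the outgoing radiation field
\begin{equation}\label{eq:S}
\mathcal SF(u,\omega)=\lim_{t\to\infty}(r\partial_t\phi^F)(t,r\omega)\big|_{r_*=t-u};
\end{equation}
see Proposition~\ref{prop:forward}.
Radiation that crosses a horizon or leaves through another end is not observed.
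The inverse problem is to recover \((X,\g,V)\) from \(\mathcal S\).

Let \(N^2=-\g(\partial_t,\partial_t)\), and let \(M\) be the component of \(\{N^2>0\}\subset\Sigma\) that contains all large spheres of the end.
Thus \(\R\times M\) is the exterior of the ergoregion.
On this set,
\begin{equation}\label{eq:optical}
\hat\g:=N^{-2}\g=-(\dd t+\beta)^2+h,
\qquad
\hat P:=N^3PN^{-1}=\Box_{\hat\g}+q.
\end{equation}
Here \(h\) is a Riemannian metric that measures round-trip travel times, the one-form \(\beta\) describes rotation, and \(q\in\cO^{-3}\) is a potential.
The manifold \(M\), the mass, and the three coefficients \(h,\beta,q\) are all unknown.

\subsection{Main theorem}

Define the optical depth and, for \(T\in(-\infty,\infty]\), the visible region by
\[
\dep(x)=\lim_{R\to\infty}\bigl(\dist_h(x,\{r=R\})-r_*(R)\bigr),
\qquad
M(T)=\{x\in M:2\dep(x)<T\}.
\]
The limit exists by Lemma~\ref{lem:normal}, and \(M(\infty)=M\).

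\begin{theorem}\label{thm:main}
For \(j=1,2\), let \((X_j,\g_j,V_j)\) be admissible with mass \(m_j\).
Let \(T\in(-\infty,\infty]\), and assume \(m_1>0\) if \(T\) is finite.
Suppose that
\begin{equation}\label{eq:data}
\mathcal S_1F=\mathcal S_2F\quad\text{on }\{u<T\}
\qquad\text{for every }F\in C_c^\infty(\{v>0\}).
\end{equation}
Then \(m_1=m_2\), and there is a diffeomorphism
\[
\Phi:\R\times M_1(T)\longrightarrow\R\times M_2(T),
\qquad
\Phi(t,x)=(t+\alpha(x),\Psi(x)),
\]
with \(\alpha\in\cO^{-1}\) and \(\Psi(x)-x\in\cO^{-1}\), such that
\begin{equation}\label{eq:equivalence}
\Phi^*\hat\g_2=\hat\g_1,\qquad\Phi^*q_2=q_1.
\end{equation}
Equivalently, the function \(\Omega=(N_2\circ\Psi)/N_1\in1+\cO^{-2}\) satisfies
\begin{equation}\label{eq:gauge}
\Phi^*\g_2=\Omega^2\g_1,\qquad\Phi^*V_2=\Omega^{-3}(\Box_{\g_1}\Omega+V_1\Omega).
\end{equation}
\end{theorem}

In the following physically important cases the conformal factor is determined as well.

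\begin{corollary}\label{cor:isometry}
Under the hypotheses of Theorem~\ref{thm:main}, each of the following conditions implies \(\Phi^*\g_2=\g_1\).
\begin{enumerate}
\item[(i)] \emph{Stars.} One has \(T=\infty\) and \(V_1=V_2=0\), the field \(\partial_t\) is timelike throughout \(X_1\), and the complement of the end is relatively compact in \(\Sigma_1\).
\item[(ii)] \emph{Static black holes.} One has \(T=\infty\), \(V_1=V_2=0\), and \(\g_1=-N_1^2\dd t^2+g\).
Moreover, \(\Sigma_1\) is the interior of a manifold with boundary that is compact apart from the end, \(N_1\) and the Riemannian metric \(g\) are smooth up to the boundary, and \(N_1=0\) there.
\item[(iii)] \emph{Vacuum.} Each \(\g_j\) is Ricci flat on \(\R\times M_j(T)\).
\end{enumerate}
\end{corollary}

In (i) and (ii), the geometric conditions concern only the first spacetime.
The next theorem shows what the data cannot determine.

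\begin{theorem}\label{thm:sharp}
Let \((X,\g_1,V_1)\) be admissible.
\begin{enumerate}
\item[(i)] \emph{Conformal gauge.} Let \(\Omega\in C^\infty(\Sigma)\) be positive with \(\Omega\in1+\cO^{-2}\), and define \((\g_2,V_2)\) by \eqref{eq:gauge} with \(\Phi=\operatorname{Id}\).
Then \((X,\g_2,V_2)\) is admissible and \(\mathcal S_1=\mathcal S_2\).
\item[(ii)] \emph{Sharpness of the depth.} Let \((X,\g_2,V_2)\) also be admissible, and suppose that both metrics are static, that is, \(M_j=\Sigma\) and \(\beta_j=0\).
If \((\g_1,V_1)=(\g_2,V_2)\) over \(M_1(T)\), then \eqref{eq:data} holds.
\end{enumerate}
\end{theorem}

\begin{remark}
By time translation, \eqref{eq:data} concerns the delays \(u-v<T\).
As \(T\to-\infty\), it involves only arbitrarily small neighborhoods of spatial infinity in \(\scri^\pm\).
Such data suffice when \(m_1>0\) because a light ray with large impact parameter \(L\) has delay \(-4m_1\log L+O(1)\).
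We make no assertion about the ergoregion, and for rotating spacetimes we do not claim that \(M(T)\) is the largest region determined.
\end{remark}

\subsection{Motivation and related results}

Radiation fields were introduced by Friedlander; see \cite{Fr}.
Whether the associated linear scattering operator determines an asymptotically flat geometry has remained open.
Alexakis, Isozaki, Lassas, and Tyni \cite{AILT} recover the conformal class, even for time-dependent metrics, from scattering for a \emph{nonlinear} wave equation, and they record the linear problem as unsolved.
Their metrics are Minkowskian to infinite order at infinity, which forces the mass to vanish.
Theorem~\ref{thm:main} solves the linear problem for stationary spacetimes with the asymptotics \eqref{eq:class} and any mass.

The main difficulty is that the metric is unknown near infinity.
S\'a Barreto \cite{SB1} overcame this for asymptotically hyperbolic manifolds, using a support theorem that has no direct analogue on flat ends; see \cite{SB2} for a partial substitute on warped products.
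For short-range Riemannian metrics, Joshi and S\'a Barreto \cite{JS} recover the Taylor series at infinity.
The reconstruction of Isozaki and Lassas \cite{IL} assumes that one end is known.
For stationary Lorentzian metrics, Eskin \cite{Es} recovers the exterior of the ergoregion from measurements on a boundary at finite distance, by a form of the boundary control method of Belishev and Kurylev \cite{BK}.
For black holes, Daud\'e and Nicoleau \cite{DN1,DN2} recover the parameters of explicit families by separation of variables.

On the level of rays, stationary metrics correspond to magnetic systems, whose rigidity has been studied under simplicity assumptions \cite{DPSU,St}.
Stefanov, Uhlmann, and Vasy \cite{UV,SUV} prove local rigidity of Riemannian metrics near a convex boundary.
For the geodesic X-ray transform on asymptotically conic manifolds, see \cite{GLT,VZ,JV}.
The favorable role of positive mass near spatial infinity was found, for unique continuation on a known spacetime, by Alexakis, Schlue, and Shao \cite{ASS}.

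Our proof applies the pseudolinearization identity of Stefanov and Uhlmann \cite{SU} to the Jacobi equation in a radially parallel frame.
The principal unknowns are then the curvature and the derivative of the magnetic field.
Their X-ray transform can be inverted plane by plane, with no gauge and no loss of derivatives.
The device of treating curvature as the unknown, with transport equations for the frame, is familiar from unique continuation for the Einstein equations \cite{Al}.
The weights and the parabolic scaling follow \cite{UV,Va}.
In the interior we combine boundary control with the identification of points by their light cones, as in \cite{KLU}.

\subsection{Organization of the paper}

Section~\ref{sec:rays} constructs \(\mathcal S\) and extracts from it the mass and the deflection of distant light rays.
Section~\ref{sec:infinity} recovers \((\hat\g,q)\) near infinity.
Section~\ref{sec:continuation} develops the continuation of waves and of the geometry.
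Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, and Section~\ref{sec:scope} proves Corollary~\ref{cor:isometry} and Theorem~\ref{thm:sharp}.

\section{Recovery of the mass and of the deflection of light}\label{sec:rays}

The asymptotics \eqref{eq:class} give a smooth null infinity.
We use it to define \(\mathcal S\) and to follow Gaussian beams from \(\scri^-\) to \(\scri^+\).
The outcome is Proposition~\ref{prop:beams}, which is the input for Section~\ref{sec:infinity}.

\subsection{Null infinity and the scattering operator}

Let \(\rho\) be a positive function on \(\Sigma\) equal to \(1/r\) for large \(r\).
In the coordinates \((u,\rho,\omega)\),
\begin{equation}\label{eq:compact}
\bar\g:=\rho^2\g=2\,\dd u\,\dd\rho+\dd\omega^2-\rho^2(1-2m\rho)\dd u^2+Q(\dd\rho,\rho\,\dd\omega,\rho^2\dd u),
\end{equation}
where \(Q\) is a quadratic form with smooth coefficients.
Hence \(\bar\g\) and \(\bar P=\rho^{-3}P\rho\) extend smoothly to \(\scri^+=\{\rho=0\}\).
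For \(c=c(u,\omega)\),
\begin{equation}\label{eq:scri}
\bar\g^{u\rho}=1+O(\rho),\qquad
\bar\g^{\rho\rho}=\rho^2+O(\rho^3),\qquad
\bar P(\rho^kc)=2k\rho^{k-1}\partial_uc+O(\rho^k).
\end{equation}
The same statements hold at \(\scri^-\), with \(-v\) in place of \(u\).

For large \(C\), the differentials of \(u-C\rho\) and \(v+C\rho\) are timelike near \(\scri^+\) and \(\scri^-\), respectively.
Let \(H=\chi(r_*+C\rho)\), where \(0\leq\chi'\leq1\), \(\chi\) is constant below a large value, and \(\chi\) is eventually the identity.
Extend \(H\) to \(\Sigma\) as a constant.
Then \(t\pm H\) are time functions.
Attach a ball to \(\Sigma\) along \(\{\rho=0\}\), and extend \(\bar\g\) and \(\bar P\) across \(\scri^+\), independently of \(u\), so that \(t-H\) extends as a time function.
The new spacetime is globally hyperbolic, since it is conformal to a part of \(X\) outside a spatially compact set.
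Future causal curves cross \(\scri^+\) only outward.
Therefore \(r\phi\) is smooth up to \(\scri^+\) whenever \(\phi\) is generated by smooth Cauchy data and sources with spatially compact support.
We make the analogous extension across \(\scri^-\).

\begin{proposition}\label{prop:forward}
Problem \eqref{eq:forward} has a unique solution such that \(r\phi\) is smooth up to \(\scri^-\) and \(\phi=0\) where \(t+H\) is sufficiently negative.
The limit \eqref{eq:S} exists in \(L^2_{\mathrm{loc}}(\scri^+)\).
More generally, let \(r\phi\) be smooth up to \(\scri^-\) with trace \(F\), let \(\phi=0\) for \(t+H\leq-T_0\), and let \(P\phi\) be supported in the end.
Then
\begin{equation}\label{eq:energy}
\sup_t\int_{\{r\geq R_0,\ t-H<T_0\}}\bigl(|\partial\phi|^2+r^{-3}|\phi|^2\bigr)\dd x
\leq C_{T_0}\bigl(\|\partial_vF\|_{L^2}+\|P\phi\|_{L^1_tL^2_x}\bigr)^2.
\end{equation}
\end{proposition}

\begin{proof}
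By \eqref{eq:scri}, integration in \(v\) from \(-\infty\) determines a formal solution in powers of \(\rho\) with leading term \(F\).
Sum it by Borel's lemma, extend the error by zero across \(\scri^-\), and subtract the retarded solution with this source, as in \cite{Re}.
This proves existence.

For \eqref{eq:energy}, use the \(\partial_t\)-energy of \(\Box_\g-r^{-3}\), which is positive for large \(r\).
For \(t\ll0\), the support of \(\phi\) lies in \(\{r\geq|t|/2\}\).
The energy in \(\{t+H\leq v_1\}\) has a limit at most \(C\|\partial_vF\|^2\) as \(t\to-\infty\).
The flux through the spacelike boundary \(\{t+H=v_1\}\) has a favorable sign.
The term \((V+r^{-3})\phi\,\partial_t\phi\) is at most \(C|t|^{-3/2}\) times the energy density.
Apply Gronwall's inequality and let \(v_1\to\infty\).
On bounded time intervals the usual energy estimate applies, since the support is compact apart from the end.
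For \(t\gg0\), repeat the first argument in \(\{t-H<T_0\}\).
This proves \eqref{eq:energy} and uniqueness.

By Hardy's inequality, \(C_c^\infty\) Cauchy data are dense in the norm used here.
For such data the limit \eqref{eq:S} exists and equals \(\partial_u(r\phi)|_{\scri^+}\).
The uniform energy bound extends the convergence to \(\phi^F\).
\end{proof}

Let \(G^+\) and \(G^-\) be the retarded and advanced Green operators of \(P\).
Green's formula for \(\bar P\) gives, for compactly supported \(f\) and a universal constant \(c\neq0\),
\begin{equation}\label{eq:reciprocity}
\int_Xf\phi^F\,\dd V_\g=c\int_{\scri^-}F\,\partial_v(rG^-f)\,\dd v\,\dd\omega.
\end{equation}

\subsection{Normal coordinates}

A change of coordinates \(x\mapsto x+\cO^{-1}\), \(t\mapsto t+\cO^{-1}\), cut off to a sufficiently distant region, preserves admissibility.
It extends smoothly to \(\scri^\pm\) as the identity.
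It therefore preserves \(\phi^F\) and, by the density argument above, \(\mathcal S\).

\begin{lemma}\label{lem:normal}
After a change \(x\mapsto x+\cO^{-1}\), one has \(|\dd r_*|_h=1\) for large \(r\), and the radial lines are \(h\)-orthogonal to the spheres.
\end{lemma}

\begin{proof}
After division by \(\rho^2\), the equation \(|\dd(r_*+\varphi)|_h^2=1\) reads
\[
-2\partial_\rho\varphi+|\partial_\omega\varphi|^2+k_0(\omega)+\rho\,k_1(\rho,\omega,\dd\varphi)=0
\]
with smooth \(k_0,k_1\).
This equation is noncharacteristic at \(\rho=0\), so it has a smooth solution with \(\varphi|_{\rho=0}=0\).
The field \(\rho^{-2}\nabla_h(r_*+\varphi)\) is smooth and equals \(-\partial_\rho\) at \(\rho=0\).
The endpoint of its integral curve through \((\rho,\omega)\) is therefore \(\omega'=\omega+\cO^{-2}\).
Define \(r'=r+\cO^{-1}\) by \(r_*(r')=r_*(r)+\varphi\), and take \(r'\omega'\) as the new coordinate.
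\end{proof}

We use these coordinates from now on.
In particular, \(\dep=-r_*\) for large \(r\).

\subsection{Distant light rays and Gaussian beams}

Parametrize the null geodesics of \(\hat\g\) so that \(\dot t+\beta(\dot x)=1\).
Their projections, which we call rays, satisfy
\begin{equation}\label{eq:ray}
\nabla_{\dot x}\dot x=B\dot x,\qquad|\dot x|_h=1,\qquad h(B\,\cdot,\cdot)=\dd\beta.
\end{equation}
At \(\scri^-\), the covector of an incoming null geodesic pulls back to \(-\dd v+\eta\) with \(\eta\in T_\omega^*\mathbb S^2\).
The pair \((\omega,\eta)\) labels the ray, and \(|\eta|\) is its impact parameter.

We will repeatedly use the following \emph{scaling principle}.
Put \(\eps=1/L\), pull \(\g\) back by \((t,x)\mapsto(Lt,Lx)\), and divide by \(L^2\).
The resulting metric has mass \(\eps m\).
Its compactification \eqref{eq:compact} depends smoothly on \(\eps\), is that of Minkowski space at \(\eps=0\), and contains \(Q\) with a factor \(\eps^2\).
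Null geodesic segments that meet \(\scri^\pm\) transversally therefore depend smoothly on \(\eps\) and on their data.

Take \(L=|\eta|\) large.
Then the ray stays in \(\{r\geq L/2\}\) and reaches \(\scri^+\) at an angle \(\mathcal D(\omega,\eta)\in\mathbb S^2\).
The rescaled null coordinates satisfy \(u=Lu^\eps-2m\log L\) and \(v=Lv^\eps+2m\log L\).
The rescaled delay vanishes at \(\eps=0\), so the delay of the ray is
\begin{equation}\label{eq:delay}
u-v=-4m\log|\eta|+O(1).
\end{equation}

\begin{proposition}\label{prop:beams}
Under the hypotheses of Theorem~\ref{thm:main}, one has \(m_1=m_2\) and \(\mathcal D_1=\mathcal D_2\) for large \(|\eta|\).
If also \(\hat\g_1=\hat\g_2\) for large \(r\), then \(\int(q_1-q_2)\,\dd s=0\) along every ray with large \(|\eta|\).
\end{proposition}

\begin{proof}
Fix \((\omega,\eta)\) with \(|\eta|\) large.
Let \(F_\lambda=\chi e^{i\lambda\varphi_0}\), where \(\chi\) is a cutoff near \((1,\omega)\in\scri^-\).
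At that point we require \(\varphi_0=0\), \(\dd\varphi_0=-\dd v+\eta\), and \(\operatorname{Im}\varphi_0''>0\).
The corresponding null geodesic of \(\bar\g_j\) is a compact segment transversal to \(\scri^\pm\).
The Gaussian beam construction \cite{Ra} thus gives, for any \(n\), a function
\[
\psi_j=e^{i\lambda\varphi_j}(a_{j,0}+\lambda^{-1}a_{j,1}+\cdots)
\]
supported near this segment, with \(\psi_j|_{\scri^-}=F_\lambda\) and \(\bar P_j\psi_j=O(\lambda^{-n})\).
Estimate \eqref{eq:energy}, applied to \(\phi_j^{F_\lambda}-\rho\psi_j\), yields
\[
\mathcal S_jF_\lambda=\partial_u\psi_j|_{\scri^+}+O(\lambda^{-n})\quad\text{in }L^2_{\mathrm{loc}}.
\]
The first term has norm comparable to \(\lambda^{1/4}\) and concentrates at the endpoint of the segment.
For \(j=1\), this endpoint lies in \(\{u<T\}\), by \eqref{eq:delay} and the assumption on \(m_1\).
Hence \eqref{eq:data} forces the two endpoints to coincide.
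Their angles give \(\mathcal D_1=\mathcal D_2\), and their retarded times give \(m_1=m_2\).

If \(\hat\g_1=\hat\g_2\) for large \(r\), construct the beams for \(\rho^{-3}\hat P_j\rho\) instead; note that \(N_j=1\) on \(\scri^\pm\).
The phases and the leading amplitudes now agree.
The operators differ by \(\rho^{-2}(q_1-q_2)\), and the affine parameter has differential \(\rho^2\dd s\).
The second transport equation therefore gives
\[
a_{1,1}-a_{2,1}=\frac i2\,a_{1,0}\int(q_1-q_2)\,\dd s
\]
at the endpoint.
This difference vanishes by \eqref{eq:data}.
\end{proof}

\section{Recovery of the geometry near infinity}\label{sec:infinity}

We now show that the deflection \(\mathcal D\) determines \(h\) and \(\dd\beta\) outside a large ball.
An exact integral identity first shows that the difference of the curvatures decays faster than every power of \(r\).
An estimate with the weight \(r^\tau\), uniform as \(\tau\to\infty\), then shows that it vanishes.

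\begin{proposition}\label{prop:infinity}
Under the hypotheses of Theorem~\ref{thm:main}, after a change \(t\mapsto t+\cO^{-1}\) in \(X_2\), one has \(\hat\g_1=\hat\g_2\) and \(q_1=q_2\) for all large \(r\).
\end{proposition}

\subsection{Curvature as the unknown}

For each \(h_j\), choose the orthonormal frame \(e_j\) that is parallel along the radial lines and tends to the standard basis at infinity.
Let \(\theta_j=e_j^{-1}\) be the coframe and \(\Gamma_j\) the matrix of connection forms.
Express \(B_j\), \(\nabla B_j\), and the curvature \(\Rm_j\) in this frame.
Then
\[
\theta_j-I\in\cO^{-1},\qquad\Gamma_j\in\cO^{-2},\qquad\Rm_j,B_j\in\cO^{-3}.
\]
By Lemma~\ref{lem:normal}, \(\theta_j(\partial_{r_*})=\omega\), the matrix \(\theta_j(x)\) preserves \(x^\perp\), and \(\Gamma_j(\partial_{r_*})=0\).

A prime will denote the difference of a quantity for \(j=1\) and \(j=2\).
Set
\[
f=r^2\bigl(\Rm',(\nabla B)'\bigr),
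\qquad
\tilde f=(\theta',r\Gamma',rB').
\]
Both belong to \(\cO^{-2}\), because \(m_1=m_2\).
Contract Cartan's structure equations with \(\partial_{r_*}\) and subtract.
With \(c=(1-2m/r)^{-1}\), this gives the first two of the equations
\begin{align*}
(r\partial_r+1)\theta'&=c\,r\Gamma'\omega,\\
r\partial_r(r\Gamma')&=c\,r^2\bigl(\Rm'(\omega,\theta_1)+\Rm_2(\omega,\theta')\bigr),\\
(r\partial_r-1)(rB')&=c\,r^2(\nabla B)'(\omega),
\end{align*}
and the third holds because the frames are parallel.
Since \(r^2\Rm_2=O(1/r)\), the propagator of the homogeneous system from \(\lambda r\) to \(r\) is \(O(\lambda)\).
Integration from infinity therefore yields
\begin{equation}\label{eq:volterra}
\tilde f(x)=\int_1^\infty\mathcal T(x,\lambda)f(\lambda x)\,\dd\lambda.
\end{equation}
Here \(\mathcal T\) is bounded, and \(r\partial_x\mathcal T\) is bounded by a power of \(\lambda\).
In particular, \(f=O(r^{-k})\) implies \(\tilde f=O(r^{-k})\) for \(k\geq2\).

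The values of \(f\) are pairs \((f^R,f^B)\) consisting of an algebraic curvature tensor and an element of \(\R^3\otimes\Lambda^2\R^3\).
We write
\[
f[J,\xi,W]=\bigl\langle-f^R(J,\xi)\xi+f^B(J)\xi,W\bigr\rangle.
\]
If \(\xi\) and \(\xi'\) lie in a fixed plane and \(\xi\wedge\xi'=\pi\) is fixed, then
\begin{equation}\label{eq:planar}
\langle f^R(\xi',\xi)\xi,\xi'\rangle
\qquad\text{and}\qquad
\langle f^B(J)\xi,\xi'\rangle
\end{equation}
depend only on \(\pi\) and \(J\), and not on the direction \(\xi\).
We call them the \emph{planar components} of \(f\).
They determine \(f\) when \(\pi\) ranges over an open set of planes.
The two parts of \(f[J,\xi,W]\) have opposite parity in \(\xi\).
Hence the integrals of \(f[J,\xi,W]\) over the oriented lines of a plane, for all constant \(J,W\), give the scalar X-ray transform of each planar component on that plane.

\subsection{The integral identity}

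In the frame \(e_j\), a ray together with a Jacobi field \(J\) and its covariant derivative \(Z\) is an integral curve of the vector field \(Y_j\) given by
\begin{equation}\label{eq:jacobi}
\begin{aligned}
\dot x&=e_j\xi,&
\dot\xi&=-\Gamma_j(\dot x)\xi+B_j\xi,\\
\dot J&=-\Gamma_j(\dot x)J+Z,\qquad&
\dot Z&=-\Gamma_j(\dot x)Z-\Rm_j(J,\xi)\xi+(\nabla B_j)(J)\xi+B_jZ.
\end{aligned}
\end{equation}
Both fields preserve the constraints \(|\xi|=1\) and \(Z\perp\xi\).
Their difference is linear in \((f,\tilde f)\) and contains no derivative of these unknowns.

In the next lemma, \eqref{eq:jacobi} is rescaled by \(L=1/\eps\) as in the scaling principle.

\begin{lemma}\label{lem:identity}
Let \(\eps\) be small, and let \(y(s)=(x,\xi,J,Z)(s)\) be an integral curve of the rescaled field \(Y_1\) whose initial data satisfy
\[
\tfrac12\leq|x|\leq2,\qquad|\xi|=1,\qquad|x\cdot\xi|\leq\tfrac14|x|,\qquad|J|\leq1,\qquad Z=0.
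\]
For every \(W_0\) with \(|W_0|\leq1\), there are weights \(W(s)\) and \(\mathcal A(s)\) with \(W(0)=W_0\) and
\begin{equation}\label{eq:identity}
\int_\R\Bigl(|x|^{-2}f(Lx)[J,\xi,W]+\mathcal A\cdot\tilde f(Lx)\Bigr)\dd s=0.
\end{equation}
Moreover, the following hold uniformly.
\begin{enumerate}
\item[(a)] \(|x(s)|\) is comparable to \(\langle s\rangle\), \(\partial_s^2|x|^2\geq1\), \(|J|+|W|\leq C\langle s\rangle\), and \(|\mathcal A|\leq C\).
\item[(b)] The functions \(y,W,\mathcal A\) are smooth in \(s\), the data, and \(\eps\geq0\). Each derivative is bounded by a power of \(\langle s\rangle\).
\item[(c)] At \(\eps=0\), the curve \(x(s)\) is a line, \(\xi,J,W\) are constant, and \(\mathcal A=0\).
\end{enumerate}
\end{lemma}

\begin{proof}
The acceleration \(\ddot x\) is \(O(\eps r^{-2})\).
This gives the assertions about \(x\) in (a), and \(\pm x\cdot\xi\geq-|x|/2\) for \(\pm s\geq0\).
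Since \(\Gamma_1,B_1\) are skew and \(\Rm_1,\nabla B_1=O(r^{-3})\), Gronwall's inequality shows that \(J/r\) and \(Z\) are bounded.
In the variables
\begin{equation}\label{eq:bvar}
(\log r,\ \omega,\ \xi,\ J/r,\ Z),
\end{equation}
the fields \(rY_j\) have bounded derivatives along the curve.
As \(\int_0^s\dd s/r=O(1+\log\langle s\rangle)\), another application of Gronwall's inequality proves (b) for \(y\).

Let \(\Theta_j(x,\xi)\) be the outgoing angle and \(A_j(x,\xi)=(\omega_j,\eta_j)\) the incoming label of the \(j\)th ray through \((x,\xi)\).
Extend \(\Theta_j\) to be homogeneous of degree one in \(\xi\).
Let \(\Pi_j(y)\) be the derivative of \(\Theta_j\) along the variation \((e_jJ,\,Z-\Gamma_j(e_jJ)\xi)\).
Let \(\mathbf A_j(y)\) be the pair consisting of \(A_j\) and its derivative along the same variation.
Then \(\Pi_j\) and \(\mathbf A_j\) are constant along \(Y_j\).
By Proposition~\ref{prop:beams},
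\begin{equation}\label{eq:factor}
\Pi_j=\dd\mathcal D\circ\mathbf A_j
\end{equation}
with the same map \(\mathcal D\) for both \(j\).

Apply the scaling principle at the scale \(r=|x(s)|\).
For \(s\geq0\), it shows that \(\Pi_j\) is a smooth function of \((\eps/r,\omega,\xi,J/r,Z)\) near \(y(s)\).
For \(s\leq0\), the same holds for \(\mathbf A_j\), after \(\eta_j\) and its variation are divided by \(r\).
Since \(m_1=m_2\), these smooth functions differ for \(j=1,2\) by \(O(\eps^2/r^2)\).
Thus \(\Pi_2-\Pi_1\to0\) along \(y\) as \(s\to+\infty\).
For \(s\leq0\), we obtain \(\mathbf A_2-\mathbf A_1=O(\eps^2/r)\).
Hence \(\Pi_2(y(s))\) is defined, and \eqref{eq:factor} gives \(\Pi_2-\Pi_1\to0\) also as \(s\to-\infty\).
Because \(\Pi_1(y(s))\) is constant and \(Y_2\Pi_2=0\), it follows that
\begin{equation}\label{eq:SU}
\int_\R\bigl((Y_1-Y_2)\Pi_2\bigr)(y(s))\,\dd s=0.
\end{equation}

At \(\eps=0\), one has \(\Pi_2=Z\).
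We can therefore choose a constant vector \(w\) such that \(W=(\partial_Z\Pi_2)^{\mathsf T}w\) satisfies \(W(0)=W_0\).
Pairing \eqref{eq:SU} with \(w\) gives \eqref{eq:identity}.
The representations of \(\Pi_2\) just obtained prove (b).
They also show that the first derivatives of \(\Pi_2\) in the variables \eqref{eq:bvar} are \(O(r)\).
In these variables \(r(Y_1-Y_2)\) is linear in \((f,\tilde f)\) with bounded coefficients, which completes (a).
Finally, at \(\eps=0\) every occurrence of \(\tilde f\) in the equation for \(\dot Z\) is multiplied by \(Z=0\).
This proves (c).
\end{proof}

\subsection{Estimates for X-ray transforms}

Consider curves \(z(\mathbf p,\sigma)\) in \(\R^3\), with four parameters \(\mathbf p\), such that \(\mathcal G=(z,\dot z/|\dot z|)\) is a local diffeomorphism into \(\R^3\times\mathbb S^2\).
For a smooth compactly supported matrix weight \(w\), set
\[
I\varphi(\mathbf p)=\int w(\mathbf p,\sigma)\varphi(z(\mathbf p,\sigma))\,\dd\sigma.
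\]
We need two standard facts; compare \cite{FSU}.

\begin{lemma}\label{lem:xray}
There is an integer \(n\) with the following properties.
\begin{enumerate}
\item[(a)] Suppose that \(w\) is supported in a unit cube, and that \(w\), \(\dd z\), \(|\dot z|^{-1}\), and \((\dd\mathcal G)^{-1}\) are bounded by \(\Lambda\geq1\) in \(C^n\) on a fixed neighborhood of it.
Then \(\|I\varphi\|_{L^2}\leq C\Lambda^C\|\varphi\|_{H^{-1/2}}\).
\item[(b)] Let \(I^0\) be such a transform for an injectively parametrized family of lines.
If the curves and weights of \(I\) are \(\eps'\)-close to those of \(I^0\) in \(C^n\), on a fixed compact set containing the supports of the weights, then
\[
\bigl|\,\|I\varphi\|_{L^2}^2-\|I^0\varphi\|_{L^2}^2\bigr|\leq C\eps'\|\varphi\|_{H^{-1/2}}^2
\]
for small \(\eps'\).
\end{enumerate}
\end{lemma}

\begin{proof}
Write \(\|I\varphi\|^2\) as an integral over \((\mathbf p,\sigma,\sigma')\).
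Introduce the variables \(z=z(\mathbf p,\sigma)\), \(\varsigma\in\R\), and \(\nu\in\mathbb S^2\) by \(z(\mathbf p,\sigma')=z+\varsigma\nu\), where \(\varsigma\) has the sign of \(\sigma'-\sigma\).
In (b), this is a diffeomorphism.
In (a), it is one after \(w\) is split into \(C\Lambda^C\) pieces of diameter \(c\Lambda^{-C}\).
Hence
\[
I^*I\varphi(z)=\iint A(z,\varsigma,\nu)\varphi(z+\varsigma\nu)\,\dd\varsigma\,\dd\nu
\]
with \(A\) smooth and compactly supported.
The symbol \(\iint Ae^{i\varsigma\nu\cdot\zeta}\dd\varsigma\,\dd\nu\) and its \(z\)-derivatives are \(O(\langle\zeta\rangle^{-1})\).
The norm of this operator from \(H^{-1/2}\) to \(H^{1/2}\) is thus bounded in terms of finitely many derivatives of \(A\) and the size of its support.
These quantities are polynomially bounded in (a), and \(A-A^0=O(\eps')\) in (b).
\end{proof}

\subsection{Vanishing of the difference}

\begin{proof}[Proof of Proposition~\ref{prop:infinity}]
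\noindent\emph{Step 1: decay to infinite order.}
Suppose that \(f=r^{-k}f^0(\omega)+O(r^{-k-1})\) with \(k\geq2\).
Multiply \eqref{eq:identity} by \(L^k\) and let \(L\to\infty\).
By \eqref{eq:volterra} and Lemma~\ref{lem:identity}(a), the integrand is dominated by \(C\langle s\rangle^{-k}\).
By Lemma~\ref{lem:identity}(c) and homogeneity, the integral of \(r^{-k-2}f^0[J,\xi,W]\) vanishes over every line that misses the origin.
On a plane that misses the origin, the planar components are thus integrable functions with zero X-ray transform.
They vanish, so \(f^0=0\).
By induction, \(f=O(r^{-k})\) for every \(k\).

\medskip
\noindent\emph{Step 2: anisotropic local norms.}
Let \(\delta>0\) be small and put \(\tau=\delta^{-2}\).
Let \(D_x\) be the linear map that multiplies \(x\) by \(\delta\) and fixes \(x^\perp\).
Set
\[
\kappa_x(z)=x+\delta|x|D_xz,
\qquad
f_x=D_x^*(f\circ\kappa_x),
\]
where \(D_x^*\) inserts \(D_x\) in every slot of the covariant tensors \(f^R,f^B\).
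Fix a radial \(\chi\in C_c^\infty(\{|z|<1\})\) equal to one for \(|z|\leq1/2\), and define
\[
\|f\|_x=\|\chi f_x\|_{H^{-1/2}(\R^3)},
\qquad
\mathcal M(L)=\sup_{|x|\geq L}|x|^\tau\|f\|_x.
\]
The supremum is finite by Step~1.
We will find \(R\), independent of \(\delta\), such that for all small \(\delta\),
\begin{equation}\label{eq:claim}
L^\tau\|f\|_{x_0}\leq\tfrac12\mathcal M(L/2)
\qquad\text{whenever }L=|x_0|\geq R.
\end{equation}
Until the end of Step~5, unmarked norms of functions of \(z\) are \(H^{-1/2}\) norms.

By skew-symmetry, a nonzero component of \(f\) has at most two radial indices.
Hence \(\|\chi\,f\circ\kappa_x\|\leq\delta^{-2}\|f\|_x\).
Since \(\kappa_{\lambda x}=\lambda\kappa_x\), formula \eqref{eq:volterra} recovers exactly this loss:
\begin{equation}\label{eq:hardy}
\|\chi\,\tilde f\circ\kappa_x\|
\leq C\delta^{-2}|x|^{-\tau}\mathcal M(|x|)\int_1^\infty\lambda^{C-\tau}\dd\lambda
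\leq C|x|^{-\tau}\mathcal M(|x|).
\end{equation}

\medskip
\noindent\emph{Step 3: the estimate for straight lines.}
Rotate so that \(x_0=L(0,0,1)\), and write \(D=\operatorname{diag}(1,1,\delta)\) and \(z=(z',z_3)\).
For \(K\geq2\), consider the lines
\[
z^0(\sigma)=(b\vartheta^\perp+\sigma\vartheta,\ c+\mu\sigma),
\qquad
\vartheta\in\mathbb S^1,\quad|b|\leq K,\quad|\mu|\leq1,\quad|c|\leq2+|b|.
\]
Let \(I^0\varphi\) be the collection of the integrals \(\int\varphi(z^0)[\mathsf a,\dot z^0,\mathsf b]\,\dd\sigma\), where \(\mathsf a,\mathsf b\) run over the standard basis.
We multiply \(I^0\) by a cutoff in \(\mathbf p=(\vartheta,b,\mu,c)\) that has uniformly bounded derivatives, equals one on this set, and is supported within distance one of it.
For \(\varphi\) supported in \(\{|z|\leq K\}\), we have
\begin{equation}\label{eq:flat}
\|\chi\varphi\|\leq C_0\|I^0\varphi\|_{L^2},
\qquad C_0\text{ independent of }K.
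\end{equation}
To see this, take a plane \(z_3=c_0+n\cdot z'\) with \(|n|\leq1\) and \(|c_0|\leq2\).
Every line in it that meets \(\supp\varphi\) belongs to the family.
By Plancherel's formula in the plane, the \(L^2(\dd b\,\dd\vartheta)\) norm of the integrals over these lines controls the \(\dot H^{-1/2}(\R^2)\) norms of the planar components \eqref{eq:planar}.
Square and integrate in \(c_0\).
The planes cover \(\supp\chi\), and \(\langle\zeta\rangle^{-1}\leq|\zeta'|^{-1}\), so we control the planar components of \(\chi\varphi\) in \(H^{-1/2}(\R^3)\).
Integration in \(n\) proves \eqref{eq:flat}, because these components determine the tensors.

\medskip
\noindent\emph{Step 4: comparison with the rays.}
Let \(\eps=1/L\) and \(\delta\) be small, depending on \(K\).
For each line, apply Lemma~\ref{lem:identity} with
\[
x(0)=(0,0,1)+\delta Dz^0(0),\qquad J(0)=D\mathsf a,\qquad W_0=D\mathsf b,
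\]
and with \(\dot x(0)\) a positive multiple of \(D\dot z^0\).
Define \(z(\sigma)\) by \(\kappa_{x_0}(z(\sigma))=Lx(\delta\sigma)\), and put \(k=1+|\sigma|+|b|\).
With the same cutoff in \(\mathbf p\), identity \eqref{eq:identity} becomes
\begin{equation}\label{eq:rescaled}
If_{x_0}+\tilde I(\tilde f\circ\kappa_{x_0})=0,
\qquad
I\varphi=\int|x|^{-2}\varphi(z)[D^{-1}J,D^{-1}\xi,D^{-1}W]\,\dd\sigma,
\end{equation}
where \(\tilde I\) has weight \(\mathcal A\).
We claim that, with any fixed number of derivatives in \((\mathbf p,\sigma)\),
\begin{equation}\label{eq:close}
\begin{gathered}
z-z^0,\quad D^{-1}J-\mathsf a,\quad D^{-1}\xi-\dot z^0,\quad D^{-1}W-\mathsf b,\quad|x|^{-2}-1,\quad\mathcal A\\
\text{are all }O\bigl((\eps+\delta)k^C\bigr).
\end{gathered}
\end{equation}
Indeed, by Lemma~\ref{lem:identity}(b),(c) and Taylor's formula, \(x(s)-x(0)-s\dot x(0)\) is \(\eps s^2\) times a function with polynomially bounded derivatives.
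The increments of \(\xi,J,W\) are \(\eps s\) times such functions.
Since \(s=\delta\sigma\) and \(\|\delta D^{-1}\|\leq1\), these remainders satisfy \eqref{eq:close}.
For the initial value \(\xi(0)=\theta_1\dot x(0)\), note that \(\theta_1(x_0)=I+O(\eps)\) commutes with \(D\), and that \(\theta_1(Lx(0))-\theta_1(x_0)=O(\eps\delta k)\).
This proves \eqref{eq:close}.

The same Taylor expansion bounds the differential of the flow \((z,\dot z)(0)\mapsto(z,\dot z)(\sigma)\) by \(Ck^C\).
Its determinant is bounded below, because the flow of \eqref{eq:ray} preserves Liouville measure and a linear conjugation does not change determinants.
Also \(|\dot z|\geq1/2\).
Thus Lemma~\ref{lem:xray}(a) applies on each unit cube in \((\mathbf p,\sigma)\), with \(\Lambda=Ck^C\).

\medskip
\noindent\emph{Step 5: absorption.}
Put \(\mathcal M_0=L^{-\tau}\mathcal M(L/2)\).
The initial conditions and the inequality \(\partial_s^2|x|^2\geq1\) give
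\begin{equation}\label{eq:convex}
L^{-2}|\kappa_{x_0}(z)|^2\geq1+\delta^2(c_1k^2-C)
\qquad\text{for }|z-z(\sigma)|\leq2,
\end{equation}
with \(c_1>0\).
If \(x_1=\kappa_{x_0}(\zeta)\) and \(|x_1|\geq L/2\), then \(D_{x_0}^{-1}D_{x_1}\) and its inverse are \(O(\langle\zeta\rangle)\).
The charts \(\kappa_{x_0}\) and \(\kappa_{x_1}\) are thus related by an affine map of polynomially bounded distortion.
A partition of unity, \eqref{eq:hardy}, and \eqref{eq:convex} now give, for \(\zeta=z(\sigma)\),
\begin{align*}
\|\chi(\cdot-\zeta)f_{x_0}\|+\|\chi(\cdot-\zeta)\tilde f\circ\kappa_{x_0}\|
&\leq Ck^C\bigl(1+\delta^2(c_1k^2-C)\bigr)^{-\tau/2}\mathcal M_0\\
&\leq C_nk^{-n}\mathcal M_0.
\end{align*}
The last inequality holds for any fixed \(n\) once \(\delta\) is small, because \(\tau\delta^2=1\).
In the same way, \(\chi_K=\chi(\cdot/K)\) satisfies \(\|\chi_Kf_{x_0}\|\leq C_K\mathcal M_0\).

Fix \(n\) large and sum Lemma~\ref{lem:xray}(a) over the unit cubes.
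By \eqref{eq:close}, only cubes with \(k\geq K/C\) meet the support of \(1-\chi_K\).
Hence
\[
\|I((1-\chi_K)f_{x_0})\|_{L^2}\leq CK^{-1}\mathcal M_0,
\qquad
\|\tilde I(\tilde f\circ\kappa_{x_0})\|_{L^2}\leq C(\eps+\delta)\mathcal M_0,
\]
with \(C\) independent of \(K\).
By \eqref{eq:convex}, the curves meet \(\supp\chi_K\) only for \(|\sigma|\leq CK\), so Lemma~\ref{lem:xray}(b) applies to \(\chi_Kf_{x_0}\).
Combining this with \eqref{eq:flat} and \eqref{eq:rescaled}, we obtain
\[
\|f\|_{x_0}
\leq C_0\|I^0(\chi_Kf_{x_0})\|_{L^2}
\leq\bigl(CK^{-1}+C_K(\eps+\delta)^{1/2}\bigr)\mathcal M_0.
\]
Choose first \(K\) large and then \(\eps,\delta\) small.
This proves \eqref{eq:claim}.

\medskip
\noindent\emph{Step 6: conclusion.}
By \eqref{eq:claim}, \(\mathcal M(R)\leq\frac12\mathcal M(R/2)<\infty\).
Hence \(\mathcal M(R/2)\) equals the supremum over \(R/2\leq|x|\leq R\), which is at most \(CR^\tau\).
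Thus
\[
\|f\|_x\leq C(R/|x|)^{1/\delta^2}\qquad\text{for }|x|>R.
\]
If \(f(x)\neq0\), then \(\|f\|_x\geq c\delta^2\) for some \(c>0\) and all small \(\delta\).
Letting \(\delta\to0\) shows that \(f=0\) for \(r>R\).
By \eqref{eq:volterra}, also \(\tilde f=0\) there, so \(h_1=h_2\) and \(\dd\beta_1=\dd\beta_2\).
Radial integration from infinity writes \(\beta_1-\beta_2\) as the differential of a function in \(\cO^{-1}\).
A change of \(t\) therefore gives \(\hat\g_1=\hat\g_2\).

Proposition~\ref{prop:beams} now gives \(\int(q_1-q_2)\,\dd s=0\) along all distant rays.
Repeat Steps~1--6 with this identity in place of \eqref{eq:identity}, with the scalar function \(f=q_1-q_2\in\cO^{-3}\), and with \(\tilde f=0\).
All weights then equal one, and \(f\) is its own planar component.
We conclude that \(q_1=q_2\) for large \(r\).
\end{proof}

\section{Finite-time continuation from null infinity}\label{sec:continuation}

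We next prepare the passage from the end to the interior.
Unique continuation transports equality of waves along timelike curves, and these waves separate points.
A local boundary control argument then extends the geometry by a fixed distance.

On \(\R\times M\), put \(\hat\phi^F=N\phi^F\), \(\hat G^\pm=NG^\pm N^{-3}\), and \(\hat E=\hat G^+-\hat G^-\).
Formula \eqref{eq:reciprocity} holds for these objects with the volume form of \(\hat\g\).
A subset of \(X\) lies \emph{over} \(U\) if it is contained in \(\R\times U\).
Timelike curves are future directed, and \(I^\pm,J^\pm\) denote the usual causal sets in \(X\).

\subsection{Unique continuation and separation of points}

We use the following case of Tataru's theorem \cite{Ta1,Ta2}; see \cite[Section~1.2]{LL}.
Consider a second-order operator with smooth real coefficients independent of a coordinate \(t\), and with principal symbol \(\mathsf p\).
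Suppose that, at a given point, \(\mathsf p(\dd\varphi)\neq0\) and no real covector \(\zeta\neq0\) satisfies
\begin{equation}\label{eq:tataru}
\zeta(\partial_t)=\mathsf p(\zeta)=\mathsf p(\zeta,\dd\varphi)=0.
\end{equation}
Then a smooth solution that vanishes on one side of the level set of \(\varphi\) vanishes near the point.
Over \(M\), this applies to every timelike hypersurface.
The first consequence is the familiar timelike tube property; compare \cite{Str}.

\begin{lemma}\label{lem:tube}
Let \(w\) be a distribution with \(\hat Pw=0\) on an open subset of \(\R\times M\).
Let \(\gamma_\lambda\), \(0\leq\lambda\leq1\), be a smooth family of compact timelike curves in this set, all with endpoints outside \(\supp w\).
If \(\gamma_0\) misses \(\supp w\), then so does \(\gamma_1\).
\end{lemma}

\begin{proof}
Convolution in \(t\) makes \(w\) smooth, since \(\partial_t\) is timelike, so we may assume smoothness.
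Write the curves as graphs over \(t\).
For \(\eps\) below a uniform \(\eps_0\), the tube of radius \(\eps\) about \(\gamma_\lambda\) has timelike lateral boundary, and its ends miss \(\supp w\).
If \(\gamma_\lambda\) misses the support, Tataru's theorem excludes a first contact as \(\eps\) increases to \(\eps_0\).
The set of such \(\lambda\) is therefore open and closed.
\end{proof}

In a convex normal neighborhood, every timelike curve can be deformed through timelike curves into the geodesic with the same endpoints.
Thus, for nearby points \(z_\pm\), a solution that vanishes near one timelike curve from \(z_-\) to \(z_+\) vanishes on the diamond \(I^+(z_-)\cap I^-(z_+)\).

\begin{lemma}\label{lem:scri}
Let \(U\subset M\) be open and contain \(\{r>R\}\).
Let \(w\) be a smooth solution of \(\hat Pw=0\) over \(U\) that vanishes for \(t\ll0\) over \(\{r>R\}\) and over each compact subset of \(U\).
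Suppose that its outgoing radiation field vanishes for \(u<u_1\).
Then \(w=0\) at every point from which a timelike curve over \(U\) leads to \(\scri^+\cap\{u<u_1\}\).
The time-reversed statement also holds.
\end{lemma}

\begin{proof}
We may take \(u_1\) finite.
Cutting \(w\) off to the far end exhibits it there as a retarded solution with spatially compact source.
Hence \(rw\) is smooth up to \(\scri^+\) and vanishes for \(u\leq u_0\), for some \(u_0\).
By \eqref{eq:scri}, it vanishes to infinite order on \(\scri^+\cap\{u<u_1\}\).
Extend it there by zero to \(\rho<0\).

For small \(\eps>0\), put \(\varphi=\rho+\eps(u-u_1)\).
By \eqref{eq:scri}, \(\dd\varphi\) is noncharacteristic on the compact set \(\{\rho\geq0,\ u\geq u_0,\ \varphi\leq0\}\).
For \(\rho>0\), no null covector annihilates \(\partial_u\).
At \(\rho=0\), such covectors are multiples of \(\dd\rho\), and \(\bar\g^{-1}(\dd\rho,\dd\varphi)=\eps\).
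Thus \eqref{eq:tataru} has no solution, and \(\varphi\) cannot have a negative minimum on \(\supp(rw)\).
Consequently, \(w=0\) where \(\varphi<0\) and \(\rho\) is small.

Given a timelike curve as in the statement, stop it in this region and prolong it vertically into the distant past.
Its translates toward the past have endpoints outside \(\supp w\), and a sufficiently distant translate misses \(\supp w\) entirely.
Lemma~\ref{lem:tube} concludes the argument.
\end{proof}

Write \(v_0\prec p\) if a timelike curve over \(M\) leads from \(\scri^-\cap\{v>v_0\}\) to \(p\).

\begin{lemma}\label{lem:separate}
Let \(p,p'\in\R\times M\), \(c\in\R\), and \(v_0\prec p\).
If \(\hat\phi^F(p)=c\,\hat\phi^F(p')\) for all \(F\in C_c^\infty(\{v>v_0\})\), then \(c\neq0\) and \(p=p'\).
\end{lemma}

\begin{proof}
Away from \(p\), the wave front set of \(\hat G^-\delta_p\) consists of the lifts of the past-directed null geodesics from \(p\) \cite{DH}.
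Put \(w=\hat G^-(\delta_p-c\delta_{p'})\).
Its convolutions in \(t\) are smooth off the vertical lines through \(p\) and \(p'\).
By \eqref{eq:reciprocity} and Lemma~\ref{lem:scri}, applied to these convolutions, \(w\) vanishes near \(p\) off the two lines.
Hence \(c\neq0\), every null geodesic through \(p\) passes through \(p'\), and \(t(p')\geq t(p)\).

If \(p'\neq p\), each of these geodesics enters \(I^+(p)\) after \(p'\).
Then \(\partial J^+(p)\subset\{t\leq t(p')\}\).
This is impossible, since \(\partial J^+(p)\) meets the vertical line over each \(x\) in the far end, at a time tending to infinity with \(|x|\).
\end{proof}

\subsection{Local extension of the geometry}

An \emph{equivalence} over an open set \(U\subset M_1\) is a smooth map \(\Phi(t,x)=(t+\alpha(x),\Psi(x))\) into \(\R\times M_2\) that satisfies \eqref{eq:equivalence}.
The next lemma is an interior counterpart of the local step in \cite{Es}.

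\begin{lemma}\label{lem:local}
Given compact sets \(\mathcal K_j\subset M_j\) and \(t_0>0\), there is \(d>0\) with the following property.
Let \(\Phi\) be an injective equivalence over a neighborhood \(O\) of \(y\in\mathcal K_1\), with \(\Psi(y)\in\mathcal K_2\).
Suppose that the kernels of \(\hat E_1\) and \(\Phi^*\hat E_2\) agree on \(\mathcal U\times\mathcal U\), where \(\mathcal U=(-t_0,t_0)\times O\).
Then the germ of \(\Phi\) at \(y\) extends to an equivalence over the ball \(B_{h_1}(y,d)\).
\end{lemma}

\begin{proof}
Shrink \(O\), translate time so that \(\alpha(y)=0\), and identify \(\mathcal U\) with its image.
All constructions take place within distance \(Cd\) of \((0,y)\), with \(C\) uniform.
Choose \(d\) so small that this region lies in a convex normal neighborhood over \(M_j\), and that \(Cd\ll t_0\).

Let \(p=(0,x)\) with \(0<\dist_{h_1}(x,y)<d\).
Let \(C^\pm\) be the parts of its future and past light cones over a small ball \(O'\subset O\) about \(y\).
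They are smooth graphs over \(O'\).
For \(O'\) small, any \(z_-\in C^-\) is joined to any \(z_+\in C^+\) by a timelike segment in \(\mathcal U\).

\medskip
\noindent\emph{Step 1: transfer of a point source.}
We construct a distribution \(w_p\) with \(\hat P_2w_p=0\) such that \(w_p=\hat E_1\delta_p\) on \(\mathcal U\) and, in \(X_2\),
\begin{equation}\label{eq:support}
\supp w_p\subset\bigl(J^+(z_-)\cup J^-(z_+)\bigr)\setminus\bigl(I^+(z_-)\cap I^-(z_+)\bigr)
\qquad\text{for all }z_\pm\in C^\pm.
\end{equation}

Let \(\mathcal H_j\) be the space of solutions with \(H^1\times L^2\) Cauchy data at \(t=0\) supported within distance \(Cd\) of \(y\).
By Poincar\'e's inequality, the conserved \(\partial_t\)-energy is an equivalent squared norm on \(\mathcal H_j\) when \(d\) is small.
For a real source \(f\) in \(\mathcal U\), the energy of \(\hat E_jf\) is a fixed multiple of \(\int f\,\partial_t\hat E_jf\), which does not depend on \(j\).
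Hence, if \(\hat E_1f_n\) converges in \(\mathcal H_1\), then \(\hat E_2f_n\) converges in \(\mathcal H_2\), and the limits agree on \(\mathcal U\).

Let \(\mathcal V\subset\mathcal U\) be a thin tube about a slight prolongation of the segment from \(z_-\) to \(z_+\).
A continuous functional on \(\mathcal H_1\) is the symplectic pairing with a distribution solution.
If it annihilates \(\hat E_1C_c^\infty(\mathcal V)\), this solution vanishes on \(\mathcal V\).
By Lemma~\ref{lem:tube}, it then vanishes on a fixed diamond containing \(p\).
By the Hahn--Banach theorem, every element of \(\mathcal H_1\) with data supported close to \(p\) is thus a limit of waves \(\hat E_1f_n\) with \(f_n\in C_c^\infty(\mathcal V)\).
The corresponding limit in \(\mathcal H_2\) is supported in \(J^+(\mathcal V)\cup J^-(\mathcal V)\).

Write \(\delta_0=\varphi_1^{(k)}+\varphi_2\) on the \(t\)-axis, with \(k\) large and \(\varphi_i\in C_c^{k-2}\) of small support.
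The convolutions \(\varphi_i*_t\hat E_1\delta_p\) belong to \(\mathcal H_1\).
Let \(w^{(i)}\in\mathcal H_2\) be the corresponding limits, and set \(w_p=\partial_t^kw^{(1)}+w^{(2)}\).
Then \(w_p=\hat E_1\delta_p\) on \(\mathcal U\).
By Lemma~\ref{lem:tube}, this determines the Cauchy data of \(w_p\), so \(w_p\) is independent of all choices.
Shrinking \(\mathcal V\) gives \(\supp w_p\subset J^+(z_-)\cup J^-(z_+)\).
Finally, the open segment from \(z_-\) to \(z_+\) is causally unrelated to \(p\) in \(X_1\), so \(w_p\) vanishes near it.
Lemma~\ref{lem:tube} then gives \eqref{eq:support}.

\medskip
\noindent\emph{Step 2: recovery of the metric.}
Let \(\ell(s)\) be a null geodesic of \(\hat\g_2\) that continues a generator of \(C^+\).
By propagation of singularities, \(\ell\subset\supp w_p\).
Take \(z_\pm\in C^\pm\setminus\ell\).
The curve \(\ell\) lies in \(J^+(z_-)\) exactly for \(s\geq s_-\), and in \(J^-(z_+)\) exactly for \(s\leq s_+\), with some \(s_\pm=s_\pm(z_\pm)\).
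These intervals cover \(\ell\) by \eqref{eq:support}, so \(s_-\leq s_+\).
Since \(z_\pm\notin\ell\), every \(\ell(s)\) with \(s_-<s<s_+\) lies in \(I^+(z_-)\cap I^-(z_+)\).
Hence \eqref{eq:support} forces \(s_-(z_-)=s_+(z_+)\).

The points \(z_-\) and \(z_+\) vary independently, so this common value is constant.
It defines a point \(p'\in\ell\) whose light cones contain \(C^\pm\).
Thus all generators of \(C^+\), continued in \(X_2\), meet at \(p'\).
Two of them have independent tangents there and depend smoothly on \(p\), so \(p\mapsto p'\) is smooth.
This map agrees with \(\Phi\) when \(x\) is close to \(y\).
Extend it by time translation and call it \(\Phi\) again.

If \(p\) moves along a generator of \(C^+\), then \(p'\) moves along the corresponding null geodesic of \(\hat\g_2\).
The quadratic form \(\Phi^*\hat\g_2\) therefore vanishes on an open part of the null cone of \(\hat\g_1\), so it is a multiple of \(\hat\g_1\).
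Both forms take the value \(-1\) on \(\partial_t\).
Hence \(\Phi^*\hat\g_2=\hat\g_1\).

\medskip
\noindent\emph{Step 3: recovery of the potential.}
Identify the two metrics by \(\Phi\), and decrease \(d\) by a fixed factor so that all constructions lie in the identified region.
Let \(\tau_\pm(z)\) be the times at which the future and past cones of \(z\) meet \(\R\times\{y\}\), minus the same times for \(p\).
For \(z_\pm\) over \(y\), inclusion \eqref{eq:support} reads \(\supp w_p\subset\{\tau_+\tau_-\geq0\}\).
The hypersurface \(S=\{\tau_++\tau_-=0\}\) thus meets the support only where \(\tau_+=\tau_-=0\).

Let \(z\neq p\) be such a point.
It lies on no generator of the cones from \(p\) to \(\R\times\{y\}\), because one of \(\tau_\pm\) is strictly monotone along each.
Hence the cones of \(z\) cross \(C^\pm\) transversally over \(y\).
We can then choose \(z_\pm\in C^\pm\cap I^\pm(z)\), and \eqref{eq:support} gives \(z\notin\supp w_p\).
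Therefore \(S\cap\supp w_p\subset\{p\}\).

The covectors \(\dd\tau_\pm\) at \(p\) are null, independent, and have the same time orientation.
So \(S\) is spacelike near \(p\).
Apply \(\hat P_2\) to the product of \(w_p\) with the indicator of the future of \(S\).
This gives \(w_p=\hat E_2Q\delta_p\) for a constant coefficient differential operator \(Q\) at \(p\).
Working modulo the range of \(\hat P_2\), we may assume that the principal symbol of \(Q\) is not divisible by that of \(\hat P_2\).
It then vanishes on no open part of the null cone.

By the Hadamard construction, \(\hat E_1\delta_p\) and \(\hat E_2\delta_p\) are conormal to \(C^+\) with the same nonzero principal symbol.
Since \(\hat E_2Q\delta_p=\hat E_1\delta_p\) near \(C^+\), it follows that \(Q=1\).
By antisymmetry of the kernels, \(\hat E_1f=\hat E_2f\) for \(f\in C_c^\infty(\mathcal U)\), at the points \(p\) and their small time translates.
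Thus \((q_1-q_2)\hat E_1f=0\) at \(p\).
As \(\hat E_1\delta_p\) does not vanish on \(\mathcal U\), we conclude that \(q_1=q_2\).
\end{proof}

\section{Recovery of the visible region}\label{sec:proof}

We now extend the equivalence of Proposition~\ref{prop:infinity} along paths.
The values of the waves \(\hat\phi^F\) label the points, which makes the extension independent of the path.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:beams} and~\ref{prop:infinity}, \(m_1=m_2\), and the identity is an equivalence over \(\{r>R\}\) for some \(R\) with \(-2r_*(R)<T\).

\medskip
\noindent\emph{Step 1: corresponding points.}
For \(p_j\in\R\times M_j\), write \(p_1\sim p_2\) if there is \(v_0\) with \(v_0\prec p_1\), \(v_0\prec p_2\), and
\[
\hat\phi_1^F(p_1)=\hat\phi_2^F(p_2)\qquad\text{for all }F\in C_c^\infty(\{v>v_0\}).
\]
Each point corresponds to at most one point of the other spacetime.
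Indeed, given two candidates, apply Lemma~\ref{lem:separate} with the larger of the two values \(v_0\).

For a path of \(h_1\)-length \(l\) from \(x\) to a sphere \(\{r=R'\}\) with \(R'>R\), call \(2(l-r_*(R'))\) its \emph{delay}.
Continue the path radially to infinity, and traverse it inward and then outward along a null lift, on which \(\dd t=\dd s-\beta\).
The integrals of \(\beta\) cancel, so \(u-v\) equals the delay.
If the delay is less than \(T\), then for each \(p\) over \(x\) there are \(v_0\) and a timelike curve over the path that runs
\begin{equation}\label{eq:roundtrip}
\text{from }\scri^-\cap\{v>v_0\},\quad\text{through }p,\quad\text{to }\scri^+\cap\{u<v_0+T\}.
\end{equation}

Call an equivalence \(\Phi\) over \(U\supset\{r>R\}\) \emph{good} if it is the identity over \(\{r>R\}\) and every point of \(U\) has a path in \(U\) of delay less than \(T\).
Let \(\Phi\) be good and let \(F\) be supported in \(\{v>v_0\}\).
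The difference \(\hat\phi_1^F-\Phi^*\hat\phi_2^F\) vanishes for \(t\ll0\) in the sense of Lemma~\ref{lem:scri}, by the energy estimate in Proposition~\ref{prop:forward}.
Its radiation field vanishes for \(u<v_0+T\), by \eqref{eq:data}.
Lemma~\ref{lem:scri} and \eqref{eq:roundtrip} give
\begin{equation}\label{eq:partner}
p\sim\Phi(p)\qquad\text{for all }p\text{ over }U.
\end{equation}
Thus good equivalences are injective and agree on their common domains.
Their union is a maximal good equivalence, which we again denote by \((U,\Phi)\).

\medskip
\noindent\emph{Step 2: transfer of the Green operators.}
Let \(y\in U\) have a path in \(U\) of delay less than \(T-2t_0\).
Then there are a neighborhood \(O\) of \(y\) and a single \(v_0\) such that \eqref{eq:roundtrip} holds over \(U\) for all \(p\in\mathcal U=(-t_0,t_0)\times O\).
Let \(f\in C_c^\infty(\mathcal U)\).
By Step~1 and \eqref{eq:reciprocity}, the solution
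\[
\hat G_1^-f-\Phi^*\hat G_2^-\Phi_*f
\]
of the homogeneous equation over \(U\) has zero incoming radiation field for \(v>v_0\).
By Lemma~\ref{lem:scri}, it vanishes on \(\mathcal U\).
Transposition gives the same for \(\hat G_j^+\).
Hence \(\hat E_1=\Phi^*\hat E_2\) on \(\mathcal U\times\mathcal U\).

\medskip
\noindent\emph{Step 3: the maximal domain.}
Suppose that \(U\neq M_1(T)\).
Follow a path of delay less than \(T\) inward to its first point \(x\notin U\).
Choose \(t_0>0\) so that the delay up to \(x\) is less than \(T-2t_0\).
Fix \(p\) over \(x\) and a curve as in \eqref{eq:roundtrip}, and let \(\gamma\) be its incoming part.
By Step~1, \(\hat\phi_1^F=\Phi^*\hat\phi_2^F\) on \(\gamma\setminus\{p\}\) for all \(F\) supported in \(\{v>v_0\}\).

The image of \(\gamma\setminus\{p\}\) is a timelike curve in \(X_2\).
The map \(\Phi\) preserves \(h\) and \(\dd t+\beta\), and \(|\beta_2|_{h_2}<1\) because the slices are spacelike.
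Hence \(t\) is bounded above on the image.
Since the slices are Cauchy hypersurfaces, the image has a future endpoint \(p_2\).
If \(N_2(p_2)=0\), then \(\hat\phi_1^F(p)=N_2(p_2)\phi_2^F(p_2)=0\) for all these \(F\), contrary to Lemma~\ref{lem:separate}.
Thus \(p_2\) lies over \(M_2\), and the image of the final part of the path lies in a compact subset of \(M_2\).

By Step~2, Lemma~\ref{lem:local} applies with a fixed \(d<t_0\) at all points \(y\) of the path close to \(x\).
We obtain an equivalence \(\Phi_y\) over a ball \(B\ni x\) that agrees with \(\Phi\) near \(y\).
Every point of \(B\) has a path of delay less than \(T\) that runs in \(B\) to \(y\) and then in \(U\).
Apply the translation argument of Lemma~\ref{lem:scri} over \(B\), starting from the vanishing over \(y\).
It proves \eqref{eq:partner} for \(\Phi_y\).
Hence \(\Phi_y=\Phi\) over \(B\cap U\), and the two maps form a good equivalence over \(U\cup B\).
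This contradicts maximality, so \(U=M_1(T)\).

\medskip
\noindent\emph{Step 4: conclusion.}
The map \(\Phi\) preserves delays of paths, so it takes values over \(M_2(T)\).
Since \(m_1=m_2\), we may interchange the spacetimes.
By \eqref{eq:partner}, the resulting map is the inverse of \(\Phi\).
Undoing the coordinate changes gives \(\alpha\in\cO^{-1}\) and \(\Psi(x)-x\in\cO^{-1}\).
Finally, by \eqref{eq:optical}, identity \eqref{eq:equivalence} says that \(\Phi^*\g_2=\Omega^2\g_1\) and \(\Phi^*P_2=\Omega^{-3}P_1\Omega\), which is equivalent to \eqref{eq:gauge}.
\end{proof}

\section{Optimality and scope of the main theorem}\label{sec:scope}

The conformal factor is a true gauge when the potential is unknown.
It can be fixed by a global condition or by the field equations.
We prove these assertions and then the sharpness of the visible depth.

\subsection{Removal of the conformal gauge}

\begin{proof}[Proof of Corollary~\ref{cor:isometry}]
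In cases (i) and (ii), equation \eqref{eq:gauge} gives \(\Box_{\g_1}\Omega=0\).
Equivalently, \(\operatorname{div}_{h_1}(N_1^2\nabla_{h_1}\Omega)=0\) on \(\Sigma_1\).
Let \(\chi\) be Lipschitz, equal to one on the end, and compactly supported apart from it.
Test the equation with \(\chi^2/\Omega\).
There is no flux at infinity, because \(\dd\Omega=O(r^{-3})\).
The Cauchy--Schwarz inequality gives
\[
\int\chi^2N_1^2|\dd\log\Omega|_{h_1}^2\,\dd V_{h_1}
\leq4\int N_1^2|\dd\chi|_{h_1}^2\,\dd V_{h_1}.
\]
In case (i), take \(\chi=1\).
In case (ii), the integral on the right equals \(\int N_1|\dd\chi|_g^2\,\dd V_g\), and \(N_1\) is at most a multiple of the distance to the boundary.
A logarithmic cutoff between the distances \(\eps^2\) and \(\eps\) makes it \(O(1/|\log\eps|)\).
In both cases \(\Omega\) is constant, and so \(\Omega=1\).

In case (iii), the conformal transformation law of the Ricci tensor gives \(\nabla^2(\Omega^{-1})=c\,\g_1\) for a function \(c\).
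Taking the divergence and using \(\operatorname{Ric}(\g_1)=0\) shows that \(c\) is constant.
Decay at infinity gives \(c=0\).
Thus \(\dd(\Omega^{-1})\) is parallel and tends to zero along radial lines, on which parallel transport is bounded.
Hence \(\Omega=1\) on the connected set \(M_1(T)\).
\end{proof}

\subsection{The two obstructions}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For (i), a conformal change preserves Cauchy hypersurfaces, and \(\Omega\in1+\cO^{-2}\) preserves \eqref{eq:class}.
Since \(P_2=\Omega^{-3}P_1\Omega\) and \(\Omega=1\) on \(\scri^\pm\), we have \(\phi_2^F=\Omega^{-1}\phi_1^F\) and \(\mathcal S_2=\mathcal S_1\).

For (ii), the two depth functions agree on \(M_1(T)\), and \(M_2(T)=M_1(T)\).
In a static spacetime, \(t\pm\dep\) are nondecreasing along future causal curves, because \(\dep\) is \(1\)-Lipschitz.
On the far end, \(t-\dep=v\) and \(t+\dep=u\).
If \(F\) is supported in \(\{v>0\}\), then \(\phi_1^F\) is therefore supported in \(\{t\geq\dep_1\}\).
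The difference \(\phi_2^F-\phi_1^F\) is the retarded solution for \(P_2\) with source \((P_1-P_2)\phi_1^F\).
On the support of this source, \(\dep_2\geq T/2\) and \(t\geq\dep_1\geq T/2\).
Hence the difference vanishes where \(t+\dep_2<T\), and \eqref{eq:data} follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alexakis, \emph{Unique continuation for the vacuum Einstein equations}, arXiv:0902.1131.

\bibitem{AILT} S. Alexakis, H. Isozaki, M. Lassas, and T. Tyni, \emph{Inverse scattering problems for non-linear wave equations on Lorentzian manifolds}, arXiv:2411.09354.

\bibitem{ASS} S. Alexakis, V. Schlue, and A. Shao, \emph{Unique continuation from infinity for linear waves}, Adv. Math. 286 (2016), 481--544.

\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992), 767--804.

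\bibitem{DPSU} N. S. Dairbekov, G. P. Paternain, P. Stefanov, and G. Uhlmann, \emph{The boundary rigidity problem in the presence of a magnetic field}, Adv. Math. 216 (2007), 535--609.

\bibitem{DN1} T. Daud\'e and F. Nicoleau, \emph{Recovering the mass and the charge of a Reissner--Nordstr\"om black hole by an inverse scattering experiment}, arXiv:0711.1228.

\bibitem{DN2} T. Daud\'e and F. Nicoleau, \emph{Direct and inverse scattering at fixed energy for massless charged Dirac fields by Kerr--Newman--de Sitter black holes}, arXiv:1307.2842.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972), 183--269.

\bibitem{Es} G. Eskin, \emph{Inverse hyperbolic problems and optical black holes}, Comm. Math. Phys. 297 (2010), 817--839.

\bibitem{Fr} F. G. Friedlander, \emph{Radiation fields and hyperbolic scattering theory}, Math. Proc. Cambridge Philos. Soc. 88 (1980), 483--515.

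\bibitem{FSU} B. Frigyik, P. Stefanov, and G. Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. 18 (2008), 89--108.

\bibitem{GLT} C. Guillarmou, M. Lassas, and L. Tzou, \emph{X-ray transform in asymptotically conic spaces}, arXiv:1910.09631.

\bibitem{Hi} P. Hintz, \emph{A sharp version of Price's law for wave decay on asymptotically flat spacetimes}, Comm. Math. Phys. 389 (2022), 491--542.

\bibitem{IL} H. Isozaki and M. Lassas, \emph{Inverse scattering on non-compact manifolds with general metric}, arXiv:2004.06431.

\bibitem{JV} Q. Jia and A. Vasy, \emph{The tensorial X-ray transform on asymptotically conic spaces}, Inverse Probl. Imaging 18 (2024).

\bibitem{JS} M. S. Joshi and A. S\'a Barreto, \emph{Recovering asymptotics of metrics from fixed energy scattering data}, Invent. Math. 137 (1999), 127--143.

\bibitem{KLU} Y. Kurylev, M. Lassas, and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018), 781--857.

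\bibitem{LL} C. Laurent and M. L\'eautaud, \emph{Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves}, arXiv:1506.04254.

\bibitem{Ra} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in Studies in Partial Differential Equations, MAA Stud. Math. 23 (1982), 206--248.

\bibitem{Re} A. D. Rendall, \emph{Reduction of the characteristic initial value problem to the Cauchy problem and its applications to the Einstein equations}, Proc. Roy. Soc. London Ser. A 427 (1990), 221--239.

\bibitem{SB1} A. S\'a Barreto, \emph{Radiation fields, scattering, and inverse scattering on asymptotically hyperbolic manifolds}, Duke Math. J. 129 (2005), 407--480.

\bibitem{SB2} A. S\'a Barreto, \emph{A support theorem for the radiation fields on asymptotically Euclidean manifolds}, arXiv:0709.3650.

\bibitem{St} P. Stefanov, \emph{The Lorentzian scattering rigidity problem and rigidity of stationary metrics}, arXiv:2212.13213.

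\bibitem{SU} P. Stefanov and G. Uhlmann, \emph{Rigidity for metrics with the same lengths of geodesics}, Math. Res. Lett. 5 (1998), 83--96.

\bibitem{SUV} P. Stefanov, G. Uhlmann, and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021), 1--95.

\bibitem{Str} A. Strohmaier, \emph{The Reeh--Schlieder property for quantum fields on stationary spacetimes}, Comm. Math. Phys. 215 (2000), 105--118.

\bibitem{Ta1} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995), 855--884.

\bibitem{Ta2} D. Tataru, \emph{Unique continuation for operators with partially analytic coefficients}, J. Math. Pures Appl. 78 (1999), 505--521.

\bibitem{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. 205 (2016), 83--120.

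\bibitem{Va} A. Vasy, \emph{A semiclassical approach to geometric X-ray transforms in the presence of convexity}, arXiv:2012.14307.

\bibitem{VZ} A. Vasy and E. Zachos, \emph{The X-ray transform on asymptotically conic spaces}, arXiv:2204.11706.

\end{thebibliography}

\end{document}
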